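\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Yin}{Y_{\mathrm{in}}}
\newcommand{\Yout}{Y_{\mathrm{out}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Unique continuation at the pressure speed and time-optimal recovery of discontinuous Lam\'e parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\subset\RR^3$ be an isotropic elastic body whose density and Lam\'e parameters may jump across smooth interfaces. Elastic waves spread at the pressure speed, but unique continuation is known only at the slower shear speed, and in a homogeneous body nothing more is true. We prove that for a residual set of parameters it holds at the pressure speed. For these media, local boundary measurements of duration $2T$ determine the density, the Lam\'e parameters and their jumps up to pressure travel time $T$. This region is the largest possible, no geometric condition is needed, and the competing piecewise smooth medium is arbitrary. We also show that blind scattering control then removes multiple scattering in the whole pressure domain of influence.
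\end{abstract}

\section{Introduction}

Inverse problems for the scalar wave equation rest on two facts that fit together exactly. Waves sent in from the boundary for a time $T$ stay within travel time $T$ of it. By Tataru's unique continuation theorem \cite{Tataru}, they also approximate every function supported there. Belishev's boundary control method \cite{Bel07} uses this to recover a smooth wave speed to depth $T$ from measurements of duration $2T$. The scattering control method of Caday, de Hoop, Katsnelson and Uhlmann uses it to remove multiple reflections in an unknown medium \cite{Control} and to recover piecewise smooth speeds \cite{Acoustic}.

For elastic waves the two facts no longer fit. Supports spread at the pressure speed $c_P$, while the unique continuation theorem of Eller, Isakov, Nakamura and Tataru \cite{EINT} propagates vanishing only at the shear speed $c_S<c_P$. For constant parameters this cannot be improved, as a plane shear wave shows. Accordingly, approximate controllability is known in the shear domain of influence \cite{BL}, and the boundary control method has been carried out for a model system whose two modes decouple \cite{Bel06}. See \cite{Yi} for a recent discussion of this gap. In \cite{CHKU}, the paper from which we start, the missing sharp form of Tataru's theorem is identified as the obstacle to both boundary control and blind scattering control in elasticity.

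Uniqueness theorems have therefore been proved by other means. Microlocal methods recover smooth parameters when the geometry is simple or convexly foliated \cite{Rachele,SUV18,Zhai}, and piecewise smooth parameters under a convex foliation condition \cite{CHKU,SUV21,BHKU}. The static problem with smooth parameters and full data was solved recently \cite{OAIelastic,DD}. Diao, Dong, Durdiev and Zhou \cite{DDDZ} recover all three parameters, when they are sufficiently smooth, from dynamic data on the whole boundary. Their observation time exceeds twice the time that \emph{shear} waves need to fill the body.

Our main result is that the homogeneous case is misleading: for a generic medium, the sharp form of Tataru's theorem is true. Fix a bounded smooth domain $\Omega\subset\RR^3$ and a possibly empty collection $\Gamma$ of smooth interfaces in it. Let $\mathcal M_\Gamma$ be the space of media $\m=(\rho,\lambda,\mu)$ that are smooth on each side of $\Gamma$, and let $d_P$ be the pressure travel time. Precise definitions are in \S\ref{s:data}.

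\begin{theorem}\label{t:uc}
There is a dense $G_\delta$ set $\mathcal G\subset\mathcal M_\Gamma$ with the following property. Let $\m\in\mathcal G$ and let $u\in H^1((-T,T)\times\Omega)$ solve the elastic wave equation. Suppose that $u=0$ on $(-T,T)\times V$ for an open set $V\subset\Omega$, or that its displacement and traction vanish on $(-T,T)\times V$ for an open set $V\subset\p\Omega$. Then
\[
u(t,x)=0\qquad\text{whenever}\qquad |t|+d_P(x,V)<T .
\]
\end{theorem}

The reason is mode conversion. A shear front passing over a small inhomogeneity produces a pressure wave that outruns it. In one space dimension this precursor can be cancelled by another pressure wave. In three dimensions the field of a point scatterer has an evanescent part that a source-free wave cannot cancel. So a shear front can survive only if the wave nearly vanishes at the scatterers. A generic smooth medium behaves as if it had weak scatterers everywhere, and it carries no shear fronts at all.

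Let $\Lambda^{2T}_\Sigma$ be the Dirichlet-to-Neumann map with sources and receivers on $(0,2T)\times\Sigma$, where $\Sigma\subset\p\Omega$ is any nonempty open set.

\begin{theorem}\label{t:inv}
Let $\m\in\mathcal G$, and let $\tilde\m\in\mathcal M_{\tilde\Gamma}$ be any medium, with any interfaces $\tilde\Gamma$. If $\Lambda^{2T}_\Sigma=\tilde\Lambda^{2T}_\Sigma$, then
\[
\rho=\tilde\rho,\quad\lambda=\tilde\lambda,\quad\mu=\tilde\mu
\qquad\text{in }\{x\in\Omega\setminus(\Gamma\cup\tilde\Gamma): d_P(x,\Sigma)<T\}.
\]
\end{theorem}

By finite speed of propagation, $\Lambda^{2T}_\Sigma$ does not depend on the parameters where $d_P(x,\Sigma)>T$. Thus the data determine everything that they can depend on. Trapped rays, caustics and total reflection are all allowed. The proof also covers the outside measurement operator of \cite{CHKU}.

Finally, \cite[Appendix B]{CHKU} asks how much multiple scattering can be removed without knowing the medium. It is shown there that the scattering control equation gives control in the shear domain of influence, and the full acoustic result is judged to be out of reach. In Appendix \ref{a:sc} we prove the full result for $\m\in\mathcal G$: the scattering control series isolates the almost direct transmission at pressure depth $T$.

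The use of Baire category to show that a typical smooth equation lacks solutions which analytic equations have goes back to Lewy \cite{Lewy}; see also \cite{JT}. Our test functions come from the analytic WKB method \cite{Sj}, and we pass from decay of a Laplace transform to vanishing as in \cite{Tataru}. The isometry in \S\ref{s:inv} is that of the boundary control method. A kernel that solves one equation in each variable, tested on solutions common to both media, is also central to the recent solution of the anisotropic Calder\'on problem \cite{OAIcalderon}.

\section{The data map}\label{s:data}

\subsection{Geometric setup}
Let $\Omega\subset\RR^3$ be bounded and connected, with smooth boundary. Let $\Gamma\subset\Omega$ be a finite union of disjoint, closed, smooth surfaces. A \emph{medium} $\m=(\rho,\lambda,\mu)\in\mathcal M_\Gamma$ consists of real functions, smooth up to the boundary in each component of $\Omega\setminus\Gamma$, such that $\rho$, $\mu$ and $3\lambda+2\mu$ have positive lower bounds. With the $C^\infty$ topology on the closure of each component, $\mathcal M_\Gamma$ is an open subset of a Fr\'echet space, and hence a Baire space.

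The wave speeds are $c_P=\sqrt{(\lambda+2\mu)/\rho}$ and $c_S=\sqrt{\mu/\rho}$. The distance $d_P$ is the infimum of the lengths, in the metric $c_P^{-2}dx^2$, of piecewise smooth paths in $\overline\Omega$ that meet $\Gamma\cup\p\Omega$ finitely often. When a medium is extended beyond $\Omega$, we count $\p\Omega$ among its interfaces.

\subsection{Elastic waves}
The elastic wave operator is
\[
Q=\rho\,\p_t^2-L,\qquad Lu=\dv\big(\lambda(\dv u)I+\mu(\nabla u+\nabla u^T)\big).
\]
A \emph{solution} is an $H^1_{\rm loc}$ weak solution of $Qu=0$, so displacement and traction are continuous across interfaces. For $\varphi\in C_c^\infty(\RR)$, the time convolution $u^\varphi=\varphi*_tu$ is again a solution. It is smooth away from the interfaces because $L$ is elliptic. Statements about supports extend by this regularization to waves with $L^2$ initial displacement.

Solutions propagate at speed at most $c_P$, also in the presence of a homogeneous Dirichlet condition. A \emph{cylinder} is the product of a bounded open time interval and a ball. By \emph{compactness} we mean the following consequence of Rellich's theorem. If $\m_n\to\m$ uniformly and $u_n$ are solutions for $\m_n$ that are bounded in $H^1$ of a cylinder, then a subsequence converges weakly in $H^1$, and strongly in $L^2$, to a solution for $\m$.

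For $f\in C_c^\infty((0,2T)\times\Sigma)$, let $u^f$ be the solution in $\Omega$ with boundary value $f$ and zero initial data. Then $\Lambda^{2T}_\Sigma f$ is the traction of $u^f$ on $(0,2T)\times\Sigma$.

\subsection{Fronts}
An \emph{exterior normal} to a closed set $F$ at $X\in F$ is a covector $d\Phi(X)\ne0$, where $\Phi$ is smooth and $\Phi|_F$ has a local maximum at $X$. The maximum can always be made strict. This gives a stability property:
\begin{itemize}
\item[(N)] Suppose that closed sets $F_n$ contain points converging to $X$, and that all their limit points near $X$ lie in $F$. Then every exterior normal to $F$ at $X$ is a limit of exterior normals to the $F_n$.
\end{itemize}
A \emph{front} of a solution $u$ is an exterior normal $(\sigma,\xi)\in\RR\times\RR^3$ to $\supp u$, at a point $(t,x)$ with $x$ off the interfaces. In this language the known unique continuation theorem reads as follows.

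\begin{theorem}[\cite{EINT}; see also \cite{HLLO}]\label{t:eint}
In any medium, every front satisfies $|\sigma|=c_P(x)|\xi|$ or $|\sigma|=c_S(x)|\xi|$.
\end{theorem}

That is, unique continuation holds across hypersurfaces that are noncharacteristic for both speeds. By (N), the statement for smooth solutions implies the general one.

\begin{definition}
A front with $|\sigma|=c_S(x)|\xi|$ is a \emph{shear front}. A medium is \emph{sharp} if no solution on any open subset of $\RR\times(\Omega\setminus\Gamma)$ has a shear front.
\end{definition}

\begin{lemma}\label{l:path}
Let $u$ be a solution on $(t_1,t_2)\times O$ that vanishes near $(t_1,t_2)\times\{x_0\}$. Join $x_0$ to $x_1$ by a path in $O$ that meets the interfaces finitely often and has length $l$ in the metric $c^{-2}dx^2$, where $c=c_S$. Then $u$ vanishes near $(t_1+l,t_2-l)\times\{x_1\}$. If the medium is sharp and $O\subset\Omega$, the same holds with $c=c_P$.
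\end{lemma}

\begin{proof}
Let $[t_0-a,t_0+a]\subset(t_1,t_2)$. Suppose that the closed ball of radius $c'a$ about $x_0$ lies in $O$, misses the interfaces, and has $c>c'$ on it. Consider
\[
\sqrt{(t-t_0)^2+\eps}+|x-x_0|/c' .
\]
If this function took a value below $a$ on $\supp u$, it would attain its minimum there at a point with $x\neq x_0$. This gives a front with $|\sigma|<c'|\xi|$, which is excluded. So $u$ vanishes where $|t-t_0|+|x-x_0|/c'<a$. Varying $t_0$ and taking small steps proves the lemma for paths that avoid the interfaces.

When the path reaches an interface at $x$, this gives $u=0$ on one side of the interface near $I\times\{x\}$, where $I$ is the remaining open time interval. The displacement and traction of $u$ then vanish on the interface. So $u$ is also a solution for a smooth extension of the parameters from the other side. By Theorem \ref{t:eint} it vanishes near $I\times\{x\}$, and we continue along the path.
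\end{proof}

A solution with zero displacement and traction on a boundary patch extends by zero across the patch. Theorem \ref{t:uc} therefore follows from Lemma \ref{l:path} and the next statement.

\begin{theorem}\label{t:sharp}
The sharp media contain a dense $G_\delta$ subset $\mathcal G$ of $\mathcal M_\Gamma$.
\end{theorem}

\section{A parametrix for evanescent \textit{P}-waves}\label{s:par}

In this section we construct approximate $P$-waves that detect point sources just behind a shear front.

Fix a constant medium $\m_0$ with $c_S=1$, and let $q\in(0,1)$ be its value of $c_P^{-2}$. Let $\mathcal A_\delta$ be the set of media that extend holomorphically to $\{x\in\CC^3:|x|<2\}$ and differ from $\m_0$ there by less than $\delta$. We write $\delta'$ for various positive quantities that depend only on $\m_0$ and $\delta$ and tend to zero with $\delta$. We also write $x=(x',x_3)$ and $X=(t,x)$. Dot products are bilinear.

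Let $\xi\in\RR^2$ satisfy $|\xi|^2=1-q$, and let $\delta$ be small. For $\m\in\mathcal A_\delta$ and $\zeta\in\CC$ near $1$, the Cauchy--Kovalevskaya theorem gives a holomorphic solution $\phi(x,\zeta)$ of
\[
\nabla\phi\cdot\nabla\phi=\zeta^2c_P^{-2},\qquad
\phi|_{x_3=0}=i\xi\cdot x'+2x'\cdot x',\qquad \p_3\phi\approx-1 .
\]
It is defined on a fixed neighborhood of $(0,1)$. It differs by at most $\delta'$ from the solution $\phi_0$ for $\m_0$, and
\begin{equation}\label{e:phi0}
\phi_0=i\xi\cdot x'+2x'\cdot x'-x_3\big(1+q(\zeta-1)\big)+x_3\,O(|x|+|\zeta-1|^2).
\end{equation}

\begin{lemma}\label{l:wkb}
There are $r_0,c_0>0$, depending only on $\m_0$, such that the following holds for small $\delta$. For each polynomial $p(x')$ and large $k$ there is a vector $a(x,\zeta;k)$, holomorphic and bounded uniformly in $k$ for $|x|,|\zeta-1|<r_0$, such that
\[
e^{k\phi}(\rho k^2\zeta^2-L)(e^{-k\phi}a)=O(e^{-c_0k}),\qquad
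a|_{x_3=0}=p\nabla\phi+O(1/k).
\]
Only the implied constants depend on $p$.
\end{lemma}

\begin{proof}
Put $n=\nabla\phi$, so that $n\cdot n\ne0$. The conjugated operator is $k^2P_0+kP_1+P_2$, where $P_j$ has order $j$ and
\[
P_0=(\lambda+\mu)\big((n\cdot n)I-nn^T\big).
\]
We solve $P_0a_j+P_1a_{j-1}+P_2a_{j-2}=0$ for $j\ge0$, with $a_{-1}=a_{-2}=0$. Write $a_j=\alpha_jn+w_j$ with $n\cdot w_j=0$. Since $P_0$ is invertible on $n^\perp$, the equations become
\[
w_j=-P_0^{-1}(P_1a_{j-1}+P_2a_{j-2})^\perp,\qquad
n\cdot P_1(\alpha_jn)=-n\cdot(P_1w_j+P_2a_{j-1}).
\]
The second is a transport equation along $n\cdot\nabla$, which is transversal to $\{x_3=0\}$. On this plane prescribe $\alpha_0=p$, and $\alpha_j=0$ for $j\ge1$. Choose holomorphic coordinates $y$ and an integrating factor so that the plane is $\{y_3=0\}$ and the transport operator is $\p_{y_3}$.

Choose $R\le1$ so that all coefficients are holomorphic and uniformly bounded on the polydisc of radius $2R$. Let $\ll$ denote majorization of power series, and put
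\[
\Theta_j=j!\,(R-y_1-y_2-y_3)^{-j-1}.
\]
Then $\p_{y_i}\Theta_j=\Theta_{j+1}$, $\Theta_j\ll\Theta_{j+1}$, and $(1-\sum y_i/2R)^{-1}\Theta_j\ll2\Theta_j$. Hence each of our operators of order $d$ takes a series $\ll\Theta_j$ to a series $\ll C\Theta_{j+d}$, with $C$ independent of $j$.

We have $a_0\ll C_p\Theta_0$. If $a_i\ll C_pA^i\Theta_i$ for $i<j$, then
\[
w_j\ll CC_pA^{j-1}\Theta_j,\qquad \p_{y_3}\alpha_j\ll CC_pA^{j-1}\Theta_{j+1}.
\]
Integrating in $y_3$ gives $a_j\ll C_pA^j\Theta_j$, provided $A$ is large, independently of $p$. So $|a_j|\le C'_pA_1^jj!$ on a smaller polydisc. Take $a=\sum_{j\le k/(eA_1)}k^{-j}a_j$.
\end{proof}

We now superpose these waves in $\zeta$. The model shear front is the surface $\theta=0$, where
\[
\theta=t-x_3+|x'|^2,
\]
and the solutions to be tested will be essentially supported in $\theta\ge0$. Put $\theta_-=\max(-\theta,0)$ and $\Delta_\beta=\{x:x_3=0,\ |x|<\beta\}$.

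\begin{lemma}\label{l:test}
There are $\kappa,r_1,c_1,\beta_0>0$, depending only on $\m_0$ and with $2\kappa r_1<1$, such that the following holds for small $\delta$. Let $\m\in\mathcal A_\delta$, let $x^1,\dots,x^m\in\Delta_{\beta_0}$ be distinct, and fix $j\le m$ and $e\in\RR^3$. For large $k$ there is a smooth $v_k$ on $\{|X|<r_1\}$ such that
\begin{align}
Qv_k&=O(e^{-c_1k}),\label{e:v1}\\
|\p^\alpha v_k|&\le C_\alpha k^{|\alpha|+1}\exp\big(k(\delta'+2\theta_--\tfrac12|X|^2)\big)+C_\alpha e^{-c_1k},\label{e:v2}\\
v_k(t,x^i)&=\delta_{ij}\exp\big(-k(t+\kappa t^2+2|x^j|^2)\big)\,e+O(e^{-c_1k}).\label{e:v3}
\end{align}
The multiplicative constants may depend on the points.
\end{lemma}

\begin{proof}
Choose three distinct vectors $\xi^l$ on the circle $|\xi|^2=1-q$, with phases $\phi^l$. After shrinking $r_0$, the three vectors $\nabla\phi^l$ are uniformly independent. Choose polynomials with $p_i(x^{i'})=\delta_{ii'}$, and let $V_{il}=e^{-k\phi^l}a_{il}$ be the corresponding waves from Lemma \ref{l:wkb}. Then
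\[
e^{2k|x^{i'}|^2}V_{il}(x^{i'},\zeta)=\delta_{ii'}\,\omega_{il}\nabla\phi^l(x^i,\zeta)+O(1/k),\qquad|\omega_{il}|=1 .
\]
For large $k$ this $3m\times3m$ matrix has a bounded inverse, holomorphic in $\zeta$. So there is a combination $V$ of the $V_{il}$, with bounded holomorphic coefficients, such that
\[
V(x^i,\zeta)=\delta_{ij}\exp(-2k|x^j|^2)\,e
\]
exactly. Put $s_0=r_0/4$ and
\[
v_k(t,x)=\sqrt{\frac{k}{4\pi\kappa}}\int_{-s_0}^{s_0}
\exp\Big(-k\zeta t+\frac{k(\zeta-1)^2}{4\kappa}\Big)V(x,\zeta)\,ds,\qquad\zeta=1+is .
\]
The number $\kappa$ is chosen below, and $r_1$ after it. Since $|\zeta t+\phi^l|\le C|X|$, Lemma \ref{l:wkb} gives \eqref{e:v1} for small $r_1$. At $x=x^i$ the integral is a truncated Gaussian integral, which gives \eqref{e:v3}.

For \eqref{e:v2}, differentiate under the integral and move the contour to $\re\zeta=1+b$, where $b=\kappa(t-qx_3)$. For small $r_1$ the two horizontal segments contribute $O(e^{-c_1k})$. On the new vertical segment, \eqref{e:phi0} shows that if $|x|$ is small compared with $1/\kappa$, then
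\begin{align*}
\re\Big(-\zeta t-\phi^l_0+\frac{(\zeta-1)^2}{4\kappa}\Big)
&\le-(t-x_3)-b(t-qx_3)+\frac{b^2}{2\kappa}-2|x'|^2+C|x_3||x|\\
&=-\theta-|x'|^2-\frac\kappa2(t-qx_3)^2+C|x_3||x|=:E .
\end{align*}
Here $C$ does not depend on $\kappa$. On $\theta=0$ we have $t-qx_3=(1-q)x_3-|x'|^2$. Because $q<1$, we can fix $\kappa$ so large that $E\le-\frac12|X|^2$ on $\theta=0$ near the origin. Also $-2\le\p_t(E+\frac12|X|^2)\le0$ near the origin. Hence $E\le2\theta_--\frac12|X|^2$ for $|X|<r_1$. Replacing $\phi_0^l$ by $\phi^l$ adds at most $\delta'$.
\end{proof}

\section{Proof of Theorem \ref{t:sharp}}\label{s:proof}

\subsubsection*{Summary of the proof}
Suppose that a solution vanishes at $e_3=(0,0,1)$ until time $1$, in a medium with $c_S\approx1$. Lemma \ref{l:path} shows that it vanishes at $-e_3$ until time about $-1$. We place many weak point scatterers on a small disc between the two points. Testing against the waves of \S\ref{s:par} forces the solution to be small on the disc for some extra time, and so also at $-e_3$.

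The gain in time is independent of how weak the scatterers are, and of the norm in which their weakness is measured. A chain of small copies of this device therefore carries vanishing faster than $c_S$ by a fixed factor, after an arbitrarily small perturbation of the medium. This is incompatible with a shear front, and Baire's theorem finishes the proof.

We keep the notation of \S\ref{s:par}, and put
\[
D_0=(-7,7)\times B(0,\tfrac32),\qquad
\Yin=(-7,1)\times B(e_3,\gamma),\qquad
\Yout=(-2,-1+\gamma)\times B(-e_3,\gamma).
\]

\begin{prop}\label{p:gain}
There are $\gamma,\delta\in(0,\frac14)$, depending only on $\m_0$, with the following property. Given $\m\in\mathcal A_\delta$, $N\ge4$ and $\eps>0$, there are $\eps'>0$ and $b\in C_c^\infty(B(0,\frac12))$ with $\|b\|_{C^N}<\eps$ such that every solution on $D_0$ for the medium $(\rho+b,\lambda,\mu)$ satisfies
\[
\|u\|_{H^1(D_0)}\le1,\quad\|u\|_{L^2(\Yin)}<\eps'\quad\Longrightarrow\quad\|u\|_{L^2(\Yout)}<\eps .
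\]
\end{prop}

Below, $\varphi$ ranges over $C_c^\infty(-\delta,\delta)$. Suppose that $u$ is a solution on $D_0$, for a smooth medium within $2\delta$ of $\m_0$, and that
\begin{equation}\label{e:in}
u=0\quad\text{near }(-7,1)\times\{e_3\}.
\end{equation}
For $|x|<\frac12$ we have $|x-e_3|\le1-x_3+|x'|^2$. So Lemma \ref{l:path} gives
\begin{equation}\label{e:void}
u^\varphi=0\quad\text{on }\{t>-4,\ |x|<\tfrac12,\ \theta<-\delta'\}.
\end{equation}

\begin{lemma}\label{l:points}
There are $\tau,\beta_1>0$, depending only on $\m_0$, such that the following holds for small $\delta$. Let $\m\in\mathcal A_\delta$ and $N\ge4$, and let $x^1,\dots,x^m\in\Delta_{\beta_1}$ be distinct. There are $b_K\in C_c^\infty(B(0,\frac12))$, tending to zero in $C^N$ as $K\to\infty$, with this property. If solutions $u_K$ for $(\rho+b_K,\lambda,\mu)$ satisfy \eqref{e:in} and converge weakly in $H^1(D_0)$ to $u$ along a sequence $K\to\infty$, then
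\begin{equation}\label{e:pts}
u^\varphi(t,x^j)=0\qquad\text{for }-4<t<\tau,\quad 1\le j\le m,\quad\text{and all }\varphi .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $r_1<\frac12$ and $c_1\le r_1^2/10$. Choose a real $\psi\in C_c^\infty(\RR^3)$ with integral $1$ and vanishing moments of orders $1,\dots,N-1$. Define $\varrho=\varrho(K)$ and $b_K$ by
\[
\varrho^N=e^{-c_1K/3},\qquad
b_K(x)=\varrho^{N+4}\sum_{i=1}^m\varrho^{-3}\psi\Big(\frac{x-x^i}{\varrho}\Big).
\]
Then $\|b_K\|_{C^N}=O(\varrho)$. Fix $\varphi$ and put $f_K=\p_t^2u_K^\varphi$. Apply elliptic regularity repeatedly to $Lu_K^\varphi=(\rho+b_K)f_K$ and its time derivatives. This shows that all time derivatives of $u^\varphi_K$ are bounded in $H^{N+2}_{\rm loc}\subset C^N$ as functions of $x$, uniformly in $K$. In particular $f_K\to\p_t^2u^\varphi$ locally uniformly.

Let $\chi\in C_c^\infty(\{|X|<r_1\})$ equal $1$ for $|X|\le r_1/2$, and let $v_k$ be given by Lemma \ref{l:test}. Since $Qu_K^\varphi=-b_Kf_K$,
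\begin{equation}\label{e:green}
\int b_K\,f_K\cdot\chi v_k\,dX=-\int u_K^\varphi\cdot\big(\chi Qv_k+[Q,\chi]v_k\big)\,dX=O(e^{-c_1k}).
\end{equation}
For the commutator we used \eqref{e:v2}: on the support of the integrand, $|X|\ge r_1/2$ and, by \eqref{e:void}, $\theta_-\le\delta'$.

Likewise, the spatial derivatives of $f_K\cdot\chi v_k$ up to order $N$ are $O(k^{N+1}e^{\delta'k})$. Divide \eqref{e:green} by $\varrho^{N+4}$ and use the moment conditions. For $K\le k\le2K$ we get
\[
\Big|\sum_i\int(f_K\cdot\chi v_k)(t,x^i)\,dt\Big|
\le C\varrho^{-N-4}e^{-c_1k}+C\varrho^Nk^{N+1}e^{\delta'k}\le Ce^{-c_1K/4}.
\]
Here we used $N+4\le2N$. The smallness required of $\delta$ does not depend on $N$ or on the points.

Put $g(t)=t+\kappa t^2$, which is increasing for $|t|<r_1$, and
\[
F_K(z)=\int(\chi f_K)(t,x^j)\cdot e\;\exp(-zg(t))\,dt .
\]
If $4\beta_1^2\le c_1/8$, then \eqref{e:v3} gives $|F_K(k)|\le Ce^{-c_1K/8}$ on $[K,2K]$. By \eqref{e:void}, the integrand is supported where $g\ge-\eta$, with $\eta=\beta_1^2+\delta'$. So $e^{-\eta z}F_K(z)$ is bounded in $\re z\ge0$, uniformly in $K$.

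By Hopf's lemma, the harmonic measure of $[1,2]$ in the right half-plane slit along $[1,2]$ is at least $c_*z$ at $z\in(0,1)$, where $c_*>0$ is an absolute constant. After scaling by $K$, the two-constants theorem gives
\[
|F_K(z)|\le C\exp\big(-(c_1c_*/8-\eta)z\big),\qquad0<z<K .
\]
Take $\beta_1\le\min(\beta_0,r_1/4)$ and $\delta$ so small that $\eta\le\min(c_1c_*/16,\,r_1/4)$. Let $K\to\infty$. The limiting Laplace transform is $O(e^{-c_1c_*z/16})$ for all $z>0$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, $(\chi\p_t^2u^\varphi)(t,x^j)\cdot e$ vanishes where $g(t)<c_1c_*/16$.

Choose $\tau\in(0,r_1/4)$ with $g(\tau)\le c_1c_*/16$. Since $e$ is arbitrary and $u^\varphi(t,x^j)=0$ for $-4<t<-\eta$, two integrations in time give \eqref{e:pts}.
\end{proof}

\begin{lemma}\label{l:disc}
There are $\beta\in(0,\beta_1)$ and $\gamma\in(0,\frac14)$, depending only on $\m_0$, such that the following holds for small $\delta$. If a solution on $D_0$ for $\m\in\mathcal A_\delta$ satisfies \eqref{e:in}, and $u^\varphi=0$ on $(-4,\tau)\times\Delta_\beta$ for all $\varphi$, then $u=0$ on $\Yout$.
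\end{lemma}

\begin{proof}
Let $\bar c=2q^{-1/2}$, an upper bound for $c_P$, and put $\gamma=\beta/(16\bar c)$. Take $\beta$, and then $\delta$, so small that $4\gamma<\tau$ and $\beta^2+\delta'<4\gamma$.

By \eqref{e:void}, $u^\varphi$ vanishes on the half-ball $\{|x|<\beta,\ x_3>0\}$ for $-4<t\le-4\gamma$. It satisfies a homogeneous Dirichlet condition on the flat face until time $\tau$. By finite speed of propagation, it vanishes on $\{|x|<\beta/2,\ x_3>0\}$ until time $-4\gamma+\beta/(2\bar c)=4\gamma$.

Now apply Lemma \ref{l:path} from points of this half-ball near the origin. We find that $u^\varphi=0$ where
\[
-4+(1+\delta')|x|<t<4\gamma-(1+\delta')|x| .
\]
For small $\delta$ this set contains $\Yout$. Let $\varphi$ tend to the Dirac mass.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gain}]
Let $x^1,x^2,\dots$ be distinct and dense in $\Delta_\beta$. We consider only solutions with $\|u\|_{H^1(D_0)}\le1$, and use compactness three times.

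First, there is $m$ such that every solution for $\m$ that vanishes on $\Yin$ and satisfies \eqref{e:pts} has $\|u\|_{L^2(\Yout)}<\eps$. Otherwise a limit as $m\to\infty$ would contradict Lemma \ref{l:disc}.

Second, take $b_K$ from Lemma \ref{l:points} for these $m$ points. For large $K$, every solution for $(\rho+b_K,\lambda,\mu)$ that vanishes on $\Yin$ has $\|u\|_{L^2(\Yout)}<\eps$. Otherwise a limit as $K\to\infty$ would contradict the first step.

Third, fix such a $K$ with $\|b_K\|_{C^N}<\eps$ and put $b=b_K$. If no $\eps'$ worked, a limit as $\eps'\to0$ would contradict the second step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
Consider cylinders $D_1,D_2\subset D$ with rational data and $\overline D\subset\RR\times(\Omega\setminus\Gamma)$, and an integer $l\ge1$. Let $\mathcal E(D,D_1,D_2,l)$ be the set of media that have a solution on $D$ with
\[
\|u\|_{H^1(D)}\le1,\qquad u|_{D_1}=0,\qquad\|u\|_{L^2(D_2)}\ge1/l .
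\]
By compactness these countably many sets are closed, so their boundaries are nowhere dense. Let $\mathcal G$ be the complement of the union of the boundaries. It is a dense $G_\delta$.

\medskip\noindent\textbf{The geometry of a shear front.}
Suppose that $\m\in\mathcal G$ has a solution $u$ with a shear front. Reverse time in $u$ if necessary. After a translation, a rotation and a change of the time unit, the front is at $X=0$, we have $c_S(0)=1$, and
\[
0\in\supp u,\qquad u=0\ \text{ on }\{t<x_3-C|X|^2\}\text{ near }0 .
\]
Let $\gamma,\delta$ be given by Proposition \ref{p:gain} for $\m_0=\m(0)$. Fix a small $r>0$ such that $|\m-\m_0|<\delta/2$ and $c_S>\frac12$ on $\overline{B(0,2r)}$, and such that $u$ vanishes near the segment
\[
[-10r,(1-\gamma/8)r]\times\{re_3\}.
\]
Choose cylinders $D_1,D_2\subset D$ from our countable family as follows. The cylinder $D$ contains $[-11r,11r]\times\overline{B(0,2r)}$, and $u\in H^1(D)$. The cylinder $D_1$ contains the segment, and $u|_{D_1}=0$. Finally, $0\in D_2\subset\{|t|,|x|<\gamma r/8\}$.

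For some $l$, the medium $\m$ lies in $\mathcal E=\mathcal E(D,D_1,D_2,l)$, and hence in its interior. That interior therefore contains a medium $\m'$ that is polynomial on $B(0,2r)$ and satisfies the same two inequalities there. We will perturb $\m'$ slightly out of $\mathcal E$.

\medskip\noindent\textbf{The chain.}
For a large integer $n$ put $h=r/2n$, and for $0\le j\le n$ let
\[
Y_j=\big(-10r+5jh,\ (1-\gamma/8)r-j(2-\gamma)h\big)\times B\big((r-2jh)e_3,\ \gamma h\big).
\]
For $1\le j\le n$ let $p_j=(r-(2j-1)h)e_3$. Fix $n$ so large that $Y_0\subset D_1$ and each rescaled medium $\m'(p_j+h\,\cdot)$ lies in $\mathcal A_\delta$.

The time interval of $Y_n$ is $(-15r/2,\,3\gamma r/8)$, and its ball is centered at $0$. By Lemma \ref{l:path}, a solution for $\m'$ that vanishes on $Y_n$ vanishes on $D_2$. From now on all solutions satisfy $\|u\|_{H^1(D)}\le1$. By compactness there are $\eps_n>0$ and a neighborhood $\mathcal U\subset\mathcal E$ of $\m'$ such that, for every medium in $\mathcal U$,
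\begin{equation}\label{e:last}
\|u\|_{L^2(Y_n)}<\eps_n\quad\Longrightarrow\quad\|u\|_{L^2(D_2)}<1/l .
\end{equation}
Choose $N\ge4$ and $\eps_*>0$ so that $\mathcal U$ contains all perturbations of the density of $\m'$ that are supported in $B(0,2r)$ and have $C^N$ norm below $\eps_*$.

Rescale space and time by $h$ about $p_j$. Then $Y_j$ is covered by finitely many time translates of $\Yout$, and the corresponding translates of $\Yin$ and $D_0$ lie in $Y_{j-1}$ and $D$. So, given $\eps_j>0$, Proposition \ref{p:gain} supplies $\eps_{j-1}>0$ and $b_j\in C_c^\infty(B(p_j,h/2))$ with $\|b_j\|_{C^N}<\eps_*$, such that
\begin{equation}\label{e:step}
\|u\|_{L^2(Y_{j-1})}<\eps_{j-1}\quad\Longrightarrow\quad\|u\|_{L^2(Y_j)}<\eps_j .
\end{equation}
This holds for every medium that equals $\m'+(b_j,0,0)$ on $B(p_j,3h/2)$. Make these choices for $j=n,n-1,\dots,1$.

The ball $B(p_j,3h/2)$ misses $\supp b_i$ for $i\ne j$. Hence the medium $\m'+(\sum b_j,0,0)\in\mathcal U$ satisfies \eqref{e:step} for every $j$, as well as \eqref{e:last}. Each of its solutions that vanishes on $D_1$ thus has $\|u\|_{L^2(D_2)}<1/l$. This contradicts $\mathcal U\subset\mathcal E$.
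\end{proof}

\section{Unique recovery of piecewise smooth parameters}\label{s:inv}

We now prove Theorem \ref{t:inv}, assuming only that $\m$ is sharp. Tildes mark objects that belong to $\tilde\m$.

\subsection{Controllability}
Attach to $\Sigma$ a thin exterior collar $W$, filled with the same constant medium in both cases, and put $M=\Omega\cup\Sigma\cup W$. Let $A$ be the Dirichlet realization of $-\rho^{-1}L$ in $L^2(M,\rho\,dx)$, and let $C(t)=\cos(t\sqrt A)$.

Consider the wave in $M$ produced by a source in $C_c^\infty((0,\infty)\times W)$. Its trace on $\p\Omega$ is smooth in time, with values in the closure of $C_c^\infty(\Sigma)$ in $H^{1/2}$. The equality of the Dirichlet-to-Neumann maps extends to such traces. So if we replace the wave inside $\Omega$ by the $\tilde\m$-wave with the same trace, we get the $\tilde\m$-wave in $M$ with the same source, up to time $2T$. It follows that
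\begin{equation}\label{e:out}
C(t)f=\tilde C(t)f\ \text{ on }W,\qquad f\in L^2(W),\quad|t|<2T .
\end{equation}
Only \eqref{e:out} is used below. For $M=\RR^3$ and $W=\RR^3\setminus\overline\Omega$, it follows from equality of the outside measurement operators of \cite{CHKU} up to time $2T$.

Put $N_s=W\cup\Sigma\cup\{x\in\Omega:d_P(x,\Sigma)<s\}$. Then
\begin{equation}\label{e:control}
\overline{\operatorname{span}}\{C(t)f: f\in L^2(W),\ |t|<s\}=L^2(N_s).
\end{equation}
One inclusion is finite speed of propagation. For the other, let $g$ be orthogonal to the span. Then $C(t)g=0$ on $W$ for $|t|<s$. Since $\m$ is sharp, Lemma \ref{l:path} gives $g=0$ on $N_s$.

We have $2C(t)C(s)=C(t+s)+C(t-s)$. So, by \eqref{e:out} and \eqref{e:control}, the rule $C(t)f\mapsto\tilde C(t)f$, for $f\in L^2(W)$ and $|t|<T$, defines an isometry
\[
J:L^2(N_T,\rho\,dx)\to L^2(M,\tilde\rho\,dx).
\]
It satisfies
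\begin{equation}\label{e:inter}
JC(t)g=\tilde C(t)Jg,\qquad g\in L^2(N_s),\quad s+|t|\le T .
\end{equation}

Let $W^*\supset W$ be the largest open subset of $N_T$ such that $J$ is the identity on $L^2(W^*)$. Since $J$ is an isometry, $\rho=\tilde\rho$ on $W^*$, and $Jg=g$ on $W^*$ for every $g$. By \eqref{e:inter}, $A=\tilde A$ on $W^*$ away from the interfaces, so $\m=\tilde\m$ there. It remains to show that $W^*$ is dense in $N_T$.

Suppose that $F=N_T\setminus W^*$ has interior points. We claim that there are a point $x_0\in F$ and a smooth surface $\Xi$ through it such that, near $x_0$, one side of $\Xi$ lies in $W^*$ and there are no interfaces off $\Xi$. Count $\Sigma$ in both $\Gamma$ and $\tilde\Gamma$, and take closures and boundaries in $N_T$.

If $\p F\not\subset\Gamma\cup\tilde\Gamma$, let $\Xi$ bound a small ball in $W^*$ that touches $F$ away from the interfaces. Otherwise let $G$ be the closure of the interior of $F$. Its boundary is nonempty, since every component of $N_T$ meets $W$. If some point of $\p G$ lies on only one of $\Gamma,\tilde\Gamma$, that surface will do. If instead $\p G\subset\Gamma\cap\tilde\Gamma$, then near a point of $\p G$ exactly one side of $\Gamma$ lies in $G$. So $\Gamma=\p G=\tilde\Gamma$ there, and we take $\Xi=\Gamma$.

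We will show that $x_0\in W^*$, which is a contradiction.

\subsection{The support of the kernel}
Let $s(x)$ be the signed Euclidean distance to $\Xi$, negative on the side that lies in $W^*$, and put $\nu=\nabla s(x_0)$. Values of parameters at $x_0$ are limits from $s>0$. Write $Jg(y)=\int K(x,y)g(x)\rho\,dx$, and let $S$ be the part of $\supp K$ where $x$ is near $x_0$ and $s(x)>0$.

\begin{lemma}\label{l:kernel}
There are $C,c>0$ such that $|x-y|\le Cs(x)$ and $s(y)\ge cs(x)$ on $S$. Every exterior normal $(\xi,\eta)$ to $S$ at $(x,y)$ satisfies
\begin{equation}\label{e:eik}
c_P(x)|\xi|\in\{\tilde c_P(y)|\eta|,\ \tilde c_S(y)|\eta|\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ be supported in $B(x,s(x)/2)$, and let $V\subset\{s<0\}$ be a ball within distance $3s(x)$ of $x$. Argue as for \eqref{e:control}, using the shear speed. This shows that $g$ lies in the closed span of the $C(t)f$ with $f\in L^2(V)$ and $|t|<C's(x)$. Since $JC(t)f=\tilde C(t)f$, finite speed of propagation gives the first inequality.

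Next, $\tilde C(t)Jg=C(t)g=0$ on $\{s<0\}$ near $x_0$, for $|t|<c's(x)$. Lemma \ref{l:path} for $\tilde\m$ gives the second inequality.

Let $\mathcal K(t,x,y)$ be the kernel of the operator in \eqref{e:inter}. It solves the wave equation of $\m$ in $(t,x)$ and that of $\tilde\m$ in $(t,y)$. By continuity in $t$ and finite speed of propagation, its support meets $\{t=0\}$ exactly in $\supp K$.

Let $\Phi|_S$ have a strict local maximum at $(x,y)$, with $d\Phi=(\xi,\eta)$ there. Maximize $\Phi-nt^2$ on $\supp\mathcal K$ near $(0,x,y)$. We get exterior normals $(\sigma_n,\xi_n,\eta_n)$ at points $(t_n,x_n,y_n)\to(0,x,y)$, with $(\xi_n,\eta_n)\to(\xi,\eta)$.

Fix $n$. Integrate $\mathcal K$ against test functions of $y$ whose supports shrink to $y_n$, and convolve in time with test functions whose supports shrink to $0$. This gives smooth solutions for $\m$. They can be chosen so that their supports contain points converging to $(t_n,x_n)$. By (N) and the sharpness of $\m$, we have $|\sigma_n|=c_P(x_n)|\xi_n|$. In the same way, Theorem \ref{t:eint} shows that $|\sigma_n|$ equals $\tilde c_P(y_n)|\eta_n|$ or $\tilde c_S(y_n)|\eta_n|$. Let $n\to\infty$.
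\end{proof}

Since $J$ is injective, the lemma also shows that $S$ has points with $x$ arbitrarily close to $x_0$. The limit points of $S$ over $\Xi$ lie on the diagonal.

\begin{lemma}\label{l:small}
On $S$ we have $|x-y|=o(s(x))$ as $x\to x_0$. Moreover, one speed $\tilde c\in\{\tilde c_P,\tilde c_S\}$ satisfies $\tilde c(x_0)=c_P(x_0)$.
\end{lemma}

\begin{proof}
For $\ell\in\RR^3$ let
\[
H(\ell)=\limsup_{(x,y)\in S,\ x\to x_0}\frac{\ell\cdot(y-x)}{s(x)} .
\]
By Lemma \ref{l:kernel}, $H$ is finite and sublinear, and $H(-\nu)<1$. Hence the map $\ell\mapsto\ell+H(\ell)\nu$ is an increasing bijection of each line parallel to $\nu$.

Fix $\ell\neq0$ and $\eps>0$, and take $r>0$ small. On $\overline S\cap\{|x-x_0|\le r\}$ consider
\[
\ell\cdot(y-x)-s(x)\big(H(\ell)-\eps+2\eps|x-x_0|^2/r^2\big).
\]
This function is positive somewhere. It is nonpositive where $s(x)=0$ or $|x-x_0|=r$. At its maximum we get an exterior normal to $S$ with $\eta=\ell$ and $\xi=-\ell-H(\ell)\nu+O(\eps+r)$. Letting $\eps,r\to0$ in \eqref{e:eik} gives
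\[
\frac{|\ell+H(\ell)\nu|}{|\ell|}\in\Big\{\frac{\tilde c_P(x_0)}{c_P(x_0)},\ \frac{\tilde c_S(x_0)}{c_P(x_0)}\Big\}.
\]
By continuity the ratio is constant on $\RR^3\setminus0$. Minimizing numerator and denominator over a line parallel to $\nu$ shows that the constant is $1$. An increasing bijection of such a line that preserves the norm is the identity. So $H=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:inv}]
For $a\in\Xi$ near $x_0$, solve
\[
c_P|\nabla\varphi_a|=1,\qquad\tilde c\,|\nabla\tilde\varphi_a|=1,\qquad
\varphi_a=\tilde\varphi_a=|x-a|^2\ \text{ on }\Xi
\]
in $\{s\ge0\}$ near $x_0$, taking the solutions that increase with $s$. Then $\varphi_a(x)\ge c(s(x)+|x-a|^2)$. By Lemma \ref{l:small},
\[
\tilde\varphi_a(y)-\varphi_a(x)=o(s(x))\quad\text{on }S,\text{ as }x,a\to x_0 .
\]

Fix a small $\eps_0>0$. Choose $r_2>0$ so small that, whenever $|a-x_0|^2<r_2/4$, this difference is at most $\eps_0r_2/8$ in absolute value on $S\cap\{\varphi_a(x)\le r_2\}$. For $0<\eps<\eps_0$ choose a smooth function $f$ with
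\[
0<f'<\eps_0,\qquad f(r)=\eps r\ \text{ on }[0,r_2/2],\qquad f(r_2)>\eps_0r_2/8 .
\]
The functions
\[
\pm\big(\tilde\varphi_a(y)-\varphi_a(x)\big)-f(\varphi_a(x))
\]
are nonpositive on $\overline S$ where $s(x)=0$ or $\varphi_a(x)=r_2$. A positive maximum on $\overline S\cap\{\varphi_a(x)\le r_2\}$ would give an exterior normal with $c_P|\xi|=1\pm f'$ and $\tilde c|\eta|=1$. Since $\tilde c_P/\tilde c_S$ is bounded away from $1$, this contradicts \eqref{e:eik} for small $\eps_0$. Letting $\eps\to0$, we find that $\tilde\varphi_a(y)=\varphi_a(x)$ on $S$ for $x$ near $x_0$.

Take $a=x_0$ and two nearby points of $\Xi$ in independent tangent directions. The three functions $\varphi_a$ are coordinates near $x_0$, and so are the $\tilde\varphi_a$. Hence $S$ lies locally in the graph $y=\Psi(x)$ of a diffeomorphism. On the side $s>0$, the operator $g\mapsto(Jg)\circ\Psi$ is bounded on $L^2$ and does not enlarge supports. It is therefore multiplication by a matrix $B(x)$.

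Let $\mathbf r(x)=b+b'\times x$ be an infinitesimal rigid motion. It is a static solution in both media. Let $g=\chi\mathbf r$, where $\chi$ is a cutoff equal to $1$ near $x_0$. For small $t$, the solution $\tilde C(t)Jg-\mathbf r$ equals $C(t)g-\mathbf r=0$ on $\{s<0\}$ near $x_0$. By Lemma \ref{l:path}, $Jg=\mathbf r$ in a full neighborhood of $x_0$. Thus
\[
B(x)\mathbf r(x)=\mathbf r(\Psi(x))
\]
near $x_0$, for every $\mathbf r$. Translations give $B=I$, and rotations then give $\Psi(x)=x$. So $J$ is the identity near $x_0$, and $x_0\in W^*$.
\end{proof}

\section{Discussion}

The proof of Theorem \ref{t:sharp} uses only perturbations supported in small balls away from the interfaces. It therefore also applies to the class of media with prescribed Taylor series on $\Gamma\cup\p\Omega$, such as media that join a given exterior smoothly. If $\lambda$ and $\mu$ are fixed and analytic off $\Gamma$, for instance piecewise constant, it shows that a generic density gives a sharp medium. Our scatterers lie in the density, so we make no claim of genericity within the class $\rho\equiv1$ of \cite{CHKU}.

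Some exceptional set is unavoidable in Theorem \ref{t:uc}, since homogeneous media violate it. We do not know whether Theorem \ref{t:inv} holds for every medium. The argument gives neither an explicit sharp medium nor a stability estimate.

\appendix
\section{Blind scattering control}\label{a:sc}

Assume that $\RR^3\setminus\overline\Omega$ is connected. Extend the medium to it by any parameters that are smooth up to $\p\Omega$ and constant outside a compact set. The domain $\Omega$ now plays the part of the initial pulse region $\Theta$ of \cite{CHKU}.

Let $\mathbf C$ be the Hilbert space of Cauchy data of finite energy on $\RR^3$. Let $R_t$ be the unitary wave group on $\mathbf C$, and let $R$ be $R_{2T}$ followed by the time reversal $(f_0,f_1)\mapsto(f_0,-f_1)$. Put
\[
\Omega_T^\star=\RR^3\setminus\{x\in\Omega:d_P(x,\p\Omega)\ge T\}.
\]
Let $\pi^\star$ and $\pi_T^\star$ be the orthogonal projections onto the closures of the data compactly supported in $\RR^3\setminus\overline\Omega$ and in $\Omega^\star_T$. Put $\bar\pi=I-\pi^\star$ and $\bar\pi_T=I-\pi_T^\star$. Their ranges consist of the data that are \emph{stationary}, meaning $Lf_0=f_1=0$, on the respective open sets.

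For an initial pulse $h_0$ supported in $\overline\Omega$, the \emph{almost direct transmission} is $h_{\rm DT}=\bar\pi_TR_Th_0$. It agrees with $R_Th_0$ at pressure depth greater than $T$ and is stationary at smaller depth. The partial sums of the scattering control series are
\[
h_k=\sum_{j=0}^k(\pi^\star R\pi^\star R)^jh_0 .
\]
They are computed from measurements outside $\Omega$ alone.

\begin{theorem}\label{t:sc}
If $\m$ is sharp, and in particular if $\m\in\mathcal G$, then
\[
R_{-T}\bar\pi R_{2T}h_k\longrightarrow h_{\rm DT}\quad\text{in }\mathbf C .
\]
Moreover, every solution $h_\infty$ of the scattering control equation $(I-\pi^\star R\pi^\star R)h_\infty=h_0$ satisfies $R_{-T}\bar\pi R_{2T}h_\infty=h_{\rm DT}$.
\end{theorem}

The second assertion is the converse sought in \cite[Appendix B]{CHKU}. With Theorem \ref{t:uc} available, the proof follows the acoustic one in \cite{Control}.

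\begin{proof}
Let $P_\pm=R_{\pm T}\bar\pi R_{\mp T}$. We first show that
\begin{equation}\label{e:ran}
\ran P_+\cap\ran P_-=\ran\bar\pi_T .
\end{equation}
Finite speed of propagation gives $R_{\pm T}\ran\pi^\star\subset\ran\pi_T^\star$, which is the inclusion $\supset$.

Conversely, let $h$ lie in the left side. Let $u$ be the wave with data $h$, and put $w=\p_tu$. The data of $u$ at $t=\pm T$ are stationary outside $\overline\Omega$. So $w=0$ where $|t\mp T|<\operatorname{dist}(x,\Omega)/\sup c_P$.

Consider the set of $x\notin\overline\Omega$ such that $w=0$ near $[-T,T]\times\{x\}$. It is open and contains all distant points. It is also closed in $\RR^3\setminus\overline\Omega$, by Lemma \ref{l:path} with the shear speed and the vanishing near $t=\pm T$. Thus $w=0$ outside $\overline\Omega$ for $|t|\le T$. Since $\m$ is sharp, Lemma \ref{l:path} now gives $w=0$ near $\{0\}\times\Omega_T^\star$. So $h$ is stationary on $\Omega^\star_T$, and \eqref{e:ran} follows.

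Put $g_k=R_{-T}\bar\pi R_{2T}h_k=P_-R_Th_k$. Since $R^2=I$ and $\bar\pi h_k=h_0$,
\[
h_{k+1}=h_k-\pi^\star R_{-2T}\bar\pi R_{2T}h_k .
\]
Hence $R_Th_{k+1}=R_Th_k-(I-P_+)g_k$, and so $g_{k+1}=P_-P_+g_k$. By von Neumann's alternating projection theorem and \eqref{e:ran}, $g_k\to\bar\pi_TP_-R_Th_0=h_{\rm DT}$.

Finally, let $h_\infty$ solve the scattering control equation, and put $g=P_-R_Th_\infty$. Then $\bar\pi h_\infty=h_0$, and the same computation gives $(I-P_+)g=0$. By \eqref{e:ran}, $g=\bar\pi_Tg=\bar\pi_TR_Th_\infty=\bar\pi_TR_Th_0$.
\end{proof}

\end{document}
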